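\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\rpp}{\mathtt{RP}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\score}{sc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Reachability Preservers: Polynomially Improved Bounds\\ and Tight Exponents Near Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abboud and Bodwin showed that $p$ demand pairs with $\sigma$ sources in an $n$-node directed graph always have a reachability preserver on $O(n+n(p\sigma/n)^{1/2})$ edges.
We show that the exponent $1/2$ can be lowered by a constant whenever $p\le n^{1-\delta}\sigma$, and that some such hypothesis is necessary.
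When $p\sigma\le n^{1+c}$ for a small constant $c>0$, we determine the exponent up to an arbitrarily small error: it is $\frac{k-1}{2k}$ for $\sigma^k\le p\le\sigma^{k+1-\eps}$.

We also show that any $n^{1/2+c}$ demand pairs have a preserver on $O(n)$ edges, which is the first polynomial improvement on the threshold $n^{1/2}$.
As applications, we obtain an $O(n^{4/7-c})$ approximation for Unweighted Directed Steiner Network and an $O(N^{2-c})$ bound for tripod packing.
\end{abstract}

\section{Introduction}

We study how many edges of a directed graph are needed to keep a given list of node pairs connected.
Consider an $n$-node graph with $n^{0.4}$ source nodes and $n^{0.6}$ demand pairs, each starting at one of the sources.
Abboud and Bodwin \cite{AB24} proved that $O(n)$ edges are enough.
Now multiply the number of pairs by a factor $\Lambda$, which is a small power of $n$.
Their bound grows to $O(n\Lambda^{1/2})$.
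Does the true answer grow at all?
Would it matter if we had started from $n^{0.3}$ sources and $n^{0.7}$ pairs, where their bound is the same?
We will see that the answer stays $O(n)$ in the first case, and is about $n\Lambda^{1/4}$ in the second.

\begin{definition}[Reachability Preservers \cite{AB24}]
Let $G=(V,E)$ be a directed graph and let $P\subseteq S\times V$.
A \emph{reachability preserver} is a subgraph that has an $s\leadsto t$ path for each $(s,t)\in P$ for which $G$ has one.
We write $\rpp(n,p,\sigma)$ for the number of edges needed in the worst case when $|V|\le n$, $|P|\le p$ and $|S|\le\sigma$.
We also set $\rpp(n,p):=\rpp(n,p,p)$ and
$$\Lambda:=p\sigma/n.$$
\end{definition}

Implicit constants may depend on the fixed parameters $k,\eps,\delta$.

\subsection{Reachability Preserver Upper Bounds}

The main theorem of \cite{AB24} is $\rpp(n,p,\sigma)=O(n+n\Lambda^{1/2})$.
For $\sigma\le n^{1/2}$, no polynomial improvement was known (see Table \ref{tab:bounds}).
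Our main result replaces $1/2$ by an exponent that depends on the integer part of $\log p/\log\sigma$.

\begin{theorem}[Sparser Reachability Preservers]\label{thm:main}
For every integer $k\ge1$ and every $\eps>0$ there is $c>0$ such that, if $p\le\sigma^{k+1-\eps}$, then
$$\rpp(n,p,\sigma)=O\left(n+n\Lambda^{\frac{k-1}{2k}+\eps}+p\sigma^{1-c}\right).$$
\end{theorem}

When $k=1$ the middle term can be removed altogether.

\begin{theorem}[Linear-Size Preservers]\label{thm:linear}
For every $\eps>0$ there is $c>0$ such that, if $p\le\sigma^{2-\eps}$, then $\rpp(n,p,\sigma)=O(n+p\sigma^{1-c})$.
In particular, for an absolute constant $c>0$,
$$\rpp(n,p)=O\left(n+p^{2-c}\right).$$
\end{theorem}

Abboud and Bodwin single out as a central open problem the number of demand pairs that always admit an $O(n)$-edge preserver, and they place it between $n^{1/2}$ and $n^{2/3}$.
The lower end has since been raised only by a factor $2^{\Omega(\log^* n)}$ \cite{BHT23}.
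Theorem \ref{thm:linear} raises it by a power of $n$.

It also shows that $p\sigma=O(n)$ is not the threshold for linear size in the region $p<n^{2/3}$, which \cite{AB24} left open.
Indeed, for each $\eps>0$ there is $c>0$ such that $O(n)$ edges suffice when $p\le n^{2/3-\eps}$ and $p\sigma\le n^{1+c}$.
(Raise $\sigma$ to $n/p$ if it is smaller, and apply the theorem.)

For large $\Lambda$, we apply Theorem \ref{thm:main} to groups of demand pairs.
This improves the bound of \cite{AB24} unless the average source has $n^{1-o(1)}$ demands.

\begin{theorem}[Improvement for All $\Lambda$]\label{thm:range}
For every $\delta>0$ there is $c>0$ such that, if $\sigma\le n$ and $p\le n^{1-\delta}\sigma$, then
$$\rpp(n,p,\sigma)=O\left(n+n\Lambda^{1/2-c}\right).$$
\end{theorem}

An inclusion-minimal preserver is its own only preserver, so it has at most $\rpp(n,p,\sigma)$ edges.
Greedy edge deletion therefore attains all of these bounds in polynomial time, as observed in \cite{AB24}.

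\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Bound} & \textbf{Range} & \textbf{Citation}\\
\midrule
$O(n+n\Lambda^{1/2})$ and $O(n+(np)^{2/3})$ & all & \cite{AB24}\\
$O(n+p^2/2^{\Omega(\log^*p)})$ & all & \cite{BHT23}\\
$O(n+n^{3/4}p^{1/2}+n^{2-\sqrt2+o(1)}p^{1/\sqrt2})$ & all & \cite{BL25}, after \cite{BHT23}\\
$O(n+n\Lambda^{\frac{k-1}{2k}+\eps}+p\sigma^{1-c})$ & $p\le\sigma^{k+1-\eps}$ & Theorem \ref{thm:main}\\
$O(n+p^{2-c})$ & all & Theorem \ref{thm:linear}\\
$O(n+n\Lambda^{1/2-c})$ & $p\le n^{1-\delta}\sigma$ & Theorem \ref{thm:range}\\
\midrule
$\Omega(n\Lambda^{1/5})$ & $n^4\sigma^6\le p^9$ & \cite{AB24}\\
$\Omega(n\Lambda^{\frac{k-1}{2k}})$ & $p\ge n^{\frac{k-1}{k+1}}\sigma$ & Theorem \ref{thm:lower}\\
\bottomrule
\end{tabular}
\caption{\label{tab:bounds} Bounds on $\rpp(n,p,\sigma)$ for $\sigma\le n$ and $p\le n\sigma$. The constant $c>0$ differs between rows.}
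\end{table}

\subsection{Approximation Algorithms: The Directed Steiner Network Problem}

\emph{Unweighted Directed Steiner Network} (UDSN) asks for a reachability preserver with the fewest edges.
In terms of $n$, the best known approximation ratio is $O(n^{4/7+\eps})$ \cite{AB24}, which improved on the $O(n^{3/5+\eps})$ of \cite{CDKL17}.
The hardest case of that algorithm lies in the range of Theorem \ref{thm:range}, so we obtain the following.

\begin{theorem}\label{thm:udsn}
For an absolute constant $c>0$, UDSN has a randomized polynomial time algorithm with approximation ratio $O(n^{4/7-c})$.
\end{theorem}

\subsection{Reachability Preserver Lower Bounds}

The exponents in Theorem \ref{thm:main} may look like artifacts of its proof.
They are matched by a construction in $k+1$ dimensions.

\begin{theorem}\label{thm:lower}
For every integer $k\ge2$, if $\sigma\le n$ and $n^{\frac{k-1}{k+1}}\sigma\le p\le n\sigma$, then
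$$\rpp(n,p,\sigma)=\Omega\left(n\Lambda^{\frac{k-1}{2k}}\right).$$
\end{theorem}

In particular, the constant $c$ in Theorem \ref{thm:range} is at most $1/(2k)$ when $\delta=2/(k+1)$, so the hypothesis on $p$ cannot be dropped.
Near linear size, the upper and lower bounds meet.

\begin{corollary}[Tight Exponents]\label{cor:tight}
For every integer $k\ge1$ and every $\eps>0$ there is $c>0$ such that, if $\sigma^k\le p\le\sigma^{k+1-\eps}$ and $1\le\Lambda\le n^c$, then
$$\Omega\left(n\Lambda^{\frac{k-1}{2k}}\right)\le\rpp(n,p,\sigma)\le O\left(n\Lambda^{\frac{k-1}{2k}+\eps}\right).$$
\end{corollary}

We do not determine $\rpp$ for large $\Lambda$, and we do not decide whether $n^{2/3}$ demand pairs always have a linear-size preserver.
Also, our constants $c$ come from a compactness argument, which gives no numerical values for them.

\subsection{Related Work}

Reachability preservers grew out of the distance preservers of Coppersmith and Elkin \cite{CE06}.
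Bodwin, Hoppenworth and Trabelsi \cite{BHT23} reduced the pairwise problem to an extremal problem on path systems, and our first step is in the same spirit.
Their upper bound, refined by Bodwin and Le \cite{BL25}, counts short forbidden configurations; it remains better than ours for large sets of unrestricted pairs.
Bodwin and Le also matched the source-restricted bound of \cite{AB24} in the online model.
Chen, Chen, Tan and Yang \cite{CCTY26} recently used the growth of neighborhoods to improve undirected distance preservers.

Our problem is also related to \emph{tripod packing}.
A set of integer triples is \emph{$2$-comparable} if, of any two of its members, one is strictly smaller than the other in at least two coordinates.
Such a subset of $[N]^3$ has at most $N^2/2^{\Omega(\log^*N)}$ members \cite{Loh15}, and can have $N^{1.546}$ members \cite{GL21}.
Gowers and Long \cite{GL21} used induction on scales to prove an $N^{2-c}$ bound when the comparison relation is acyclic, and they left the general case open.
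Our proof of Theorem \ref{thm:linear} gives a power saving in general.

\begin{corollary}\label{cor:tripod}
For an absolute constant $c>0$, every $2$-comparable subset of $[N]^3$ has $O(N^{2-c})$ members.
\end{corollary}

We borrow three tools from other areas.
Lemma \ref{lem:dimension} is a weak form of known dimension bounds for measures with controlled divergence \cite{ADHR19,Arr18}, and we include a proof by the classical monotonicity formula \cite{All72}.
Lemma \ref{lem:coloring} adapts the method of Dudley \cite{Dud74} and of Bronshtein and Ivanov \cite{BI75} for approximating convex bodies.
The random labels in Section \ref{sec:structure} are Cohen's reachability sketches \cite{Coh97}.

\section{Reachability Preserver Upper Bounds}

Here is the idea of the proof.
Sort the sources into a few classes, and give each node one coordinate per class, counting the sources of that class that reach it.
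Paths then become monotone curves.
If these curves point in more than $m$ independent directions, we can cut the instance into many small parts while cutting each path only a few times, and then use induction.
Otherwise their directions lie near the boundary of a convex body of dimension less than $m$.
We then cover that boundary by small caps and handle each cap separately.
The number of caps determines the exponent.

\subsection{Path Systems and Crossings}

\begin{definition}[Systems]
A \emph{system} consists of an acyclic directed multigraph $\Gamma$ on a node set $V$, a partition of its edges into paths, a source $s(\pi)$ for each path $\pi$, and a set $R_s\subseteq V$ for each source $s$, such that:
\begin{itemize}
\item[(P1)] No edge leaves $R_s$, and every path with source $s$ lies in $R_s$.
\item[(P2)] If $v$ lies on $\pi$ and $(u,v)$ is an edge not on $\pi$, then $u\notin R_{s(\pi)}$.
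\end{itemize}
An edge $(u,v)$ has \emph{head} $v$ and inherits the source of its path.
It \emph{crosses} $s$ if $u\notin R_s$ and $v\in R_s$.
\end{definition}

A path crosses each source at most once, and never crosses its own source.
Two edges with the same head cross each other's sources, which are therefore distinct.

Write $u\preceq v$ if $u$ reaches $v$ in $\Gamma$, allowing $u=v$.
Let $v^\uparrow:=\{y:v\preceq y\}$ and $v^\downarrow:=\{y:y\preceq v\}$.
Following a walk backwards and applying (P2) gives one more property:
\begin{itemize}
\item[(P3)] If $v$ lies on $\pi$, then every node of $v^\downarrow\cap R_{s(\pi)}$ lies on $\pi$.
\end{itemize}

\begin{lemma}\label{lem:reduction}
There is a system with at most $p$ paths, $\sigma$ sources and $n$ heads, in which no path starts at a head, such that $\rpp(n,p,\sigma)\le2n+|E(\Gamma)|$.
\end{lemma}
\begin{proof}
Take a worst-case instance.
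Spend at most $2n$ edges on an in-tree and an out-tree in each strongly connected component, and contract the components.
Let $H$ be an inclusion-minimal preserver of the resulting DAG.
Assign each edge of $H$ to one demand pair that it would disconnect if deleted.

Suppose that the edges assigned to $(s,t)$ have heads $v_1,\dots,v_r$, in order along an $s\leadsto t$ path, where $r\ge1$.
Add to $\Gamma$ a path $(o,v_1,\dots,v_r)$ with source $s$, where $o$ is a new node.
Let $R_s$ consist of the nodes reachable from $s$ in $H$ and the new nodes of the paths with source $s$.
Then $\Gamma$ is acyclic, $|E(\Gamma)|=|E(H)|$, and (P1) holds.

For (P2), let $\pi$ be the path of $(s,t)$, and let $(u,v)$ be an edge of another path $\pi'$ with $v$ on $\pi$.
These paths enter $v$ by edges that come from distinct edges $e$ and $e'=(u',v)$ of $H$, respectively.
If $s$ reached $u'$ in $H$, then the walk $s\leadsto u'\to v\leadsto t$ would avoid $e$, since $H$ is acyclic.
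So $s$ does not reach $u'$, and in particular $s(\pi')\ne s$.
The node $u$ is either the new node of $\pi'$ or a node that reaches $u'$ in $H$.
In both cases $u\notin R_s$.
\end{proof}

\paragraph{Pieces and Weights.}
A \emph{piece} $A$ is a set of edges of a system.
Its \emph{segments} are the maximal subpaths of the system's paths that it contains.
Let $S(A)$ be the set of sources of its edges, and let $n(A)$ be the number of its heads.
For $U\subseteq V$, let $A[U]$ be the set of edges of $A$ with head in $U$.

Each source $s$ has two positive weights, $f(s)$ and $w(s)$.
Edges and segments inherit $w$ from their source.
A \emph{crossing} of $A$ is a pair $(s,e)\in S(A)\times A$ in which $e$ crosses $s$, and its weight is $f(s)w(e)$.
Define
$$X(A):=\text{total weight of the crossings},\qquad W(A):=\text{total weight of the segments}.$$
With unit weights, we have $W(A)\le p$ and $X(A)\le p\sigma$ for the whole system.
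Moreover, a head of in-degree $d$ accounts for at least $d(d-1)$ crossings, so by convexity
\begin{equation}\label{eq:collision}
X(A)\ge|A|\left(\frac{|A|}{n(A)}-1\right).
\end{equation}
This is the collision argument of \cite{AB24}, and it already gives their bound.

\paragraph{The Potential.}
Fix $\beta>1$ and $0<c\le1/4$.
The \emph{potential} of a piece is
$$\Psi(A):=X(A)^{1-c}\left(W(A)\,X(A)^{1/\beta}\right)^c.$$
When $c$ is small, lowering $X$ by a constant factor pays for raising $W$ by a constant factor.
Precisely, let $A_1,A_2,\dots$ be pieces, each with its own weights.
For fixed $\eta>0$ and $K$, and for all sufficiently small $c$, H\"older's inequality gives
\begin{equation}\label{eq:drop}
\sum_jX(A_j)\le\left(1-\frac\eta2\right)X(A)\ \text{ and }\ \sum_jW(A_j)\le K\,W(A)
\quad\Longrightarrow\quad
\sum_j\Psi(A_j)\le\left(1-\frac\eta4\right)\Psi(A).
\end{equation}
Call $A$ \emph{stable} if $X(A)>0$ and $\sum_j\Psi(A[U_j])\ge\Psi(A)$ for every partition $\{U_j\}$ of $V$.
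Informally, a stable piece has dimension at most $\beta$.

The \emph{mass} $\nu(e)$ of an edge $e\in A$ is the weight of the crossings of $A$ that involve $e$, divided by $X(A)$.
Thus $\nu$ is a probability measure on $A$.
For a node set $U$, put
$$\nu(U):=\nu(A[U]),\qquad q(U):=W(A[U])/W(A).$$

Our \emph{colorings} use two special colors, \textsf{row} and \textsf{column}, and some ordinary colors.
An ordered pair of colored objects is \emph{flagged} if the first has color \textsf{row}, or the second has color \textsf{column}, or both have the same color.
When sources are colored, an edge takes the color of its source.

\begin{lemma}[Structure of Stable Pieces]\label{lem:structure}
For each integer $m\ge2$ there is $C_m\ge1$ with the following property.
For all $1<\beta<m+1$ and $0<\eps\le1/2$ there is $0<\eta\le1/4$ such that, whenever $c\le\eta$, every stable piece $A$ satisfies one of the following:
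\begin{itemize}
\item[(a)] Some $E'\subseteq A$ has $w(E')\le W(A)/\eta$ and $\nu(E')\ge\eta$.
\item[(b)] There are a node set $U$ with $\nu(U)\ge\eta$ and $q(U)\le1/\eta$, and a coloring of $S(A)$ with at most $C_m\eps^{2-m}$ colors, such that the flagged crossings with head in $U$ have total weight at most $C_m\eps^m\nu(U)X(A)$.
If $m=2$, there are only two ordinary colors.
\end{itemize}
\end{lemma}

We prove this lemma in Section \ref{sec:structure}, after deriving the theorems from it.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{lemma}\label{lem:size}
Let $m\ge2$ be an integer, $1<\beta<m+1$, and $\frac{m-2}{2m-2}<\theta<1$.
There are $c,C>0$ such that, with unit weights, every piece $A$ satisfies
$$|A|\le C\left(n(A)+n(A)^{1-\theta}X(A)^\theta+\Psi(A)\right).$$
\end{lemma}
\begin{proof}
Choose $\eps\le1/2$ so that $C_m\eps^{(2m-2)\theta-(m-2)}\le1/2$; this also gives $C_m\eps^m\le1/2$.
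Put $D:=C_m\eps^{2-m}$.
Take $\eta$ from Lemma \ref{lem:structure}, and take $c\le\eta$ small enough for \eqref{eq:drop} with $K=3/\eta$.
Finally, let $C$ be large.

Let $A$ be a counterexample with the fewest edges, and write $n,X,W,\Psi$ for its parameters.
Since $|A|>Cn$, inequality \eqref{eq:collision} gives $X\ge|A|>Cn$.
As $W\le|A|$, it follows that $W\le\Psi$.

The piece $A$ is stable.
Otherwise some node partition has $\sum_j\Psi(A[U_j])<\Psi$, and then each $A[U_j]$ is smaller than $A$.
We have $\sum_jn(A[U_j])=n$ and $\sum_jX(A[U_j])\le X$.
So adding the bounds for these pieces and applying H\"older's inequality would give the bound for $A$.

In case (a) of Lemma \ref{lem:structure}, the piece $A\setminus E'$ has at most $(1-\eta)X$ crossings and at most $2W/\eta$ segments.
By \eqref{eq:drop} and minimality,
$$|A|\le C\left(n+n^{1-\theta}X^\theta+(1-\eta/4)\Psi\right)+W/\eta.$$
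This is a contradiction once $C\ge4/\eta^2$.

In case (b), write $x:=\nu(U)$ and $n_U:=n(A[U])$.
Let $A_0:=A\setminus A[U]$, and split $A[U]$ by color into at most $D$ pieces $A_1,A_2,\dots$.
Every crossing of one of these color pieces is flagged, so
$$X(A_0)\le(1-x)X,\qquad\sum_{j\ge1}X(A_j)\le C_m\eps^mxX\le xX/2.$$
In particular, each $A_j$ is smaller than $A$.
There are at most $3W/\eta$ segments in total, so $\sum_{j\ge0}\Psi(A_j)\le\Psi$ by \eqref{eq:drop}.
Next, by H\"older's inequality and the choice of $\eps$,
$$\sum_{j\ge1}n(A_j)^{1-\theta}X(A_j)^\theta\le(Dn_U)^{1-\theta}(C_m\eps^mxX)^\theta\le\tfrac12n_U^{1-\theta}(xX)^\theta.$$
Since $xX/n_U\ge\eta C\ge(2D)^{1/\theta}$ for large $C$, we also have
$$\sum_{j\ge1}n(A_j)\le Dn_U\le\tfrac12n_U^{1-\theta}(xX)^\theta.$$
Finally, $n(A_0)=n-n_U$, and
$$(n-n_U)^{1-\theta}((1-x)X)^\theta+n_U^{1-\theta}(xX)^\theta\le n^{1-\theta}X^\theta.$$
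So the bounds for $A_0,A_1,\dots$ add up to at most the claimed bound for $A$, a contradiction.
\end{proof}

To prove Theorem \ref{thm:main}, we may assume $\eps<1/2$.
Apply Lemma \ref{lem:size} to the whole system of Lemma \ref{lem:reduction}, with
$$m=k+1,\qquad\theta=\frac{k-1}{2k}+\eps,\qquad\beta=k+2-\frac\eps2.$$
We have $W\le p$ and $X\le p\sigma\le\sigma^{k+2-\eps}$.
Hence $n^{1-\theta}X^\theta\le n\Lambda^\theta$, and
\begin{equation}\label{eq:psi}
\Psi\le p\sigma\left(\frac{(p\sigma)^{1/\beta}}{\sigma}\right)^c\le p\sigma^{1-c\eps/(2\beta)}.
\end{equation}
This proves the theorem.

\subsection{Proof of Theorem \ref{thm:linear}}

The term $n^{1-\theta}X^\theta$ paid for sharing each node among several colors.
To avoid it, we use only three edges at each node, and we change the weights during the induction.

Suppose that each source has a \emph{kind} in $\{1,2,3\}$.
A node is \emph{full} in $A$ if it is the head of edges of $A$ of all three kinds.
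Let $t(A)$ be the number of full nodes.

\begin{lemma}\label{lem:three}
For each $1<\beta<3$ there are $c,C>0$ such that, with unit weights, every piece $A$ satisfies $t(A)\le C\Psi(A)$.
\end{lemma}
\begin{proof}
Choose $\eps$ so that $\delta:=C_2\eps^2$ satisfies $128\delta^{1/3}\le1/2$.
Take $\eta$ from Lemma \ref{lem:structure} with $m=2$, and take $c\le\eta$ small enough for \eqref{eq:drop} with $K=66/(\eta\delta)$.

We consider all weightings in which the sources of kind $i$ have weights $f_i,w_i$, where $f_1f_2f_3=w_1w_2w_3=1$.
Put $L:=\sum_{i\ne j}f_iw_j$.
Its six terms form two triples, each with product $1$.
So $L\ge6$, and each term lies in $[L^{-2},L]$.
Taking ratios of terms shows that all weights lie in $[L^{-3},L^3]$.

A piece with $t(A)\ge1$ has $X(A)\ge t(A)L$ and $W(A)\ge3$, and hence $\Psi(A)\ge L^{1-c}$.
Therefore, for a fixed system with a full node, the ratio $t(A)/\Psi(A)$ attains a maximum $\kappa$ over such pieces and weightings.
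Fix a maximizer $A$, with parameters $t,X,W,\Psi$.
It is stable, because $t$ is additive over node partitions.

In case (a) of Lemma \ref{lem:structure}, inequality \eqref{eq:drop} gives $t(A\setminus E')\le(1-\eta/4)t$.
Hence
$$\eta t/4\le|E'|\le L^3W/\eta\le(X/t)^3W/\eta,$$
that is, $t^4\le4X^3W/\eta^2$.
Also $1\le t\le X$, so
$$t=t^{1-4c}\,t^{4c}\le(4/\eta^2)^cX^{1-c}W^c\le(4/\eta^2)\Psi.$$
Thus $\kappa\le4/\eta^2$, as desired.

It remains to rule out case (b).
Put $x:=\nu(U)$ and $A_0:=A\setminus A[U]$.
For each of the $64$ triples $\tau$ of colors, let $A_\tau$ consist of the edges of $A[U]$ that have kind $i$ and color $\tau_i$ for some $i$.
Every full node of $A$ is full in $A_0$ or in some $A_\tau$.
We give $A_\tau$ new weights as follows.
\begin{itemize}
\item If some $\tau_i$ is \textsf{row}, multiply $f_i$ by $\delta^{-2/3}$ and the other two $f_j$ by $\delta^{1/3}$.
\item Otherwise, if some $\tau_i$ is \textsf{column}, do the same with $w$ in place of $f$.
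\item Otherwise two kinds have the same ordinary color.
Multiply both weights of these two kinds by $\delta^{-1/3}$, and both weights of the third kind by $\delta^{2/3}$.
\end{itemize}
In each case the products of the weights remain $1$.
The weight of a flagged crossing is multiplied by at most $\delta^{-2/3}$, and that of any other crossing by at most $\delta^{1/3}$.
So $X(A_\tau)\le2\delta^{1/3}xX$ and $W(A_\tau)\le W/(\eta\delta)$.
Now \eqref{eq:drop} gives
$$t\le\kappa\Big(\Psi(A_0)+\sum_\tau\Psi(A_\tau)\Big)<\kappa\Psi=t,$$
a contradiction.
\end{proof}

To prove Theorem \ref{thm:linear}, take the system of Lemma \ref{lem:reduction}.
Split each head of in-degree $d$ into $\lfloor d/3\rfloor$ copies, each used by three of its paths, and one further copy for any remaining paths.
Each copy belongs to the same sets $R_s$ as the original, so the result is still a system.

If $T$ copies have in-degree three, then $|E(\Gamma)|\le3T+2n$.
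The three edges entering such a copy have distinct sources.
So a uniformly random assignment of kinds makes $2T/9$ nodes full in expectation, and Lemma \ref{lem:three} gives $T=O(\Psi)$.
We finish by applying \eqref{eq:psi} with $k=1$ and $\beta=3-\eps/2$.
The bound on $\rpp(n,p)$ is the case $\sigma=p$.

\begin{proof}[Proof of Corollary \ref{cor:tripod}]
Fix $i\in\{1,2,3\}$ and $y\in[N]$.
The triples with $i$th coordinate $y$, if there are any, can be ordered so that both other coordinates strictly increase.
Make them a path, starting at a new node, with its own source $s$ of kind $i$.
Let $R_s$ consist of that new node and all triples whose $i$th coordinate is at least $y$.
This is a system in which every triple is full, with $W\le3N$ and $X\le9N^2$.
Lemma \ref{lem:three} with $\beta=5/2$ gives the bound $O(N^{2-c/5})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:range}}

We may assume $\sigma\le p$ and $1\le\Lambda\le n^2$.
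Let $c_0$ be the constant of Theorem \ref{thm:main} for $k=\lceil4/\delta\rceil$ and $\eps=1/(4k)$.
Put $\gamma:=\min\{1,c_0\delta/4\}$ and $g:=\Lambda^{(1-\gamma)/2}$, and let $p_0:=p/g$ and $\sigma_0:=\sigma/g$.
Then
$$p_0\sigma_0=n\Lambda^\gamma,\qquad\sigma_0^2=\Lambda^\gamma n\sigma/p\ge n^\delta,\qquad p_0\le n^2\le\sigma_0^k.$$
Sort the demand pairs by source, and cut the list greedily into $O(g)$ groups, each with at most $p_0$ pairs and at most $\sigma_0$ sources.

We have $p_0\sigma_0^{1-c_0}\le n^{1+2\gamma-c_0\delta/2}\le n$.
So by Theorem \ref{thm:main}, each group has a preserver on $O(n\Lambda^{\gamma(1/2-1/(4k))})$ edges.
The union of these preservers has $O(n\Lambda^{1/2-\gamma/(4k)})$ edges.

\subsection{Proof of Lemma \ref{lem:structure}}\label{sec:structure}

We first prove two lemmas that do not involve graphs.
The first supplies the coloring and defines $C_m$.

\begin{lemma}\label{lem:coloring}
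For each $m\ge2$ there is $C_m\ge1$ such that the following holds for $0<\eps\le1/2$.
Let $\phi$ be a nonnegative square matrix with entry sum $1$, rank at most $m$, and $\sum_z\sqrt{\phi_{zz}}\le\eps^{m+1}$.
Then its indices have a coloring with at most $C_m\eps^{2-m}$ colors in which the flagged entries sum to less than $C_m\eps^m$.
If $m=2$, there are only two ordinary colors.
\end{lemma}
\begin{proof}
Let $b_z$ be the sum of column $z$, and scale each nonzero column to have sum $1$.
The convex hull $\mathcal K$ of the scaled columns has dimension $r\le m-1$.
By John's theorem \cite{Joh48}, we can identify its affine hull with $\rr^r\subseteq\rr^{m-1}$ so that $\mathcal K$ contains the unit ball of $\rr^r$ and lies within distance $r$ of the origin.
Let $y_z$ be the point corresponding to column $z$, with $y_z=0$ for a zero column.

The $z$th entry of a vector is a nonnegative affine function on $\mathcal K$.
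It therefore has the form $a_z(1-\langle g_z,y\rangle)$ with $a_z\ge0$ and $|g_z|\le1$.
Evaluating at the origin gives $\sum_za_z=1$.
Thus
$$\phi_{zz'}=a_zb_{z'}d_{zz'},\qquad\text{where }d_{zz'}:=1-\langle g_z,y_{z'}\rangle\in[0,m].$$

Call $z$ \emph{bad} if $d_{zz}>\eps^2$.
For bad $z$ we have $\min\{a_z,b_z\}\le\sqrt{\phi_{zz}}/\eps$.
Color it \textsf{row} if $a_z\le b_z$, and \textsf{column} otherwise.
Row $z$ has sum at most $ma_z$, so the rows and columns flagged in this way have total sum at most $m\eps^m$.

For each remaining index, let $h_z:=g_z+y_z$.
Since $|h_z|^2\ge4\langle g_z,y_z\rangle\ge3$ and $|h_z|\le m$, the number $t_z:=1/|h_z|$ lies in $[1/m,1]$.
For two such indices, the inequality $|a+b|^2\ge4\langle a,b\rangle$ gives
\begin{align*}
\tfrac14|t_zh_z-t_{z'}h_{z'}|^2&\ge\langle t_zg_z-t_{z'}g_{z'},\,t_zy_z-t_{z'}y_{z'}\rangle\\
&=(t_z-t_{z'})^2-t_z^2d_{zz}-t_{z'}^2d_{z'z'}+t_zt_{z'}(d_{zz'}+d_{z'z})\\
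&\ge d_{zz'}/m^2-2\eps^2.
\end{align*}
Partition the unit sphere of $\rr^{m-1}$ into $O(\eps^{2-m})$ caps of diameter at most $\eps$; for $m=2$ these are two points.
Group the indices by the cap containing $t_zh_z$.
Within a group, $d_{zz'}\le3m^2\eps^2$.

Subdivide the groups greedily into $O(\eps^{2-m})$ blocks, each of which is a singleton or has $\sum a_z\le\eps^{m-2}$.
For $m=2$ no subdivision is needed.
Give each block its own ordinary color.
The singletons contribute at most $\sum_z\phi_{zz}\le\eps^m$ to the flagged entries, and the other blocks contribute at most $3m^2\eps^m$.
\end{proof}

The second lemma converts rank into dimension.
Write $B_r(x)$ for the ball of radius $r$ around $x$.

\begin{lemma}[cf.\ \cite{ADHR19,Arr18}]\label{lem:dimension}
Let $\mu$ be a finite Borel measure on the torus $\rr^M/\zz^M$, and let $\phi$ be a bounded Borel function with values in the $M\times M$ matrices.
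Suppose that there is a constant $K$ such that
$$\Big|\int\sum_z\phi_{zz'}\,\partial_z\psi\,d\mu\Big|\le K\|\psi\|_\infty\qquad\text{for all }z'\text{ and all smooth }\psi.$$
Then for $\mu$-almost every $x$, we have $\mu(B_r(x))\le r^{\rank\phi(x)-o(1)}$ as $r\to0$.
\end{lemma}
\begin{proof}
By the Riesz representation theorem, the integral equals $\int\psi\,d\gamma_{z'}$ for a finite signed measure $\gamma_{z'}$.
By the differentiation theorem for Radon measures \cite[Chapter 2]{Mat95}, $\mu$-almost every $x$ satisfies
$$\int_{B_r(x)}|\phi-\phi(x)|\,d\mu=o(\mu(B_r(x)))\qquad\text{and}\qquad|\gamma_{z'}|(B_r(x))=O(\mu(B_r(x))).$$
Take such an $x$ as the origin, and let $k:=\rank\phi(0)$.
Choose a matrix $Q$ so that $\Pi:=\phi(0)Q$ is the orthogonal projection onto the column space of $\phi(0)$.
Let $g$ be smooth and nonincreasing, with $g=1$ on $[0,1/2]$ and $g=0$ on $[1,\infty)$.
Put $I(r):=\int g(|y|/r)\,d\mu(y)$, so that $\mu(B_r)\le I(2r)$.

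Test column $z'$ with $\psi(y)=g(|y|/r)(Qy)_{z'}$, and sum over $z'$.
These functions are $O(r)$ and have bounded gradients.
Replacing $\phi$ by $\phi(0)$ therefore gives
$$kI(r)+\int g'(|y|/r)\,\frac{\langle y,\Pi y\rangle}{r|y|}\,d\mu=o(\mu(B_r)).$$
Since $g'\le0$ and $\langle y,\Pi y\rangle\le|y|^2$, we get $kI(r)\le rI'(r)+o(I(2r))$.
Let $h(r):=r^{-k}I(r)$.
Integrating from $r$ to $2r$ gives $h(r)\le h(2r)+o(h(4r))$.
Hence $h(2^{-j})\le2^{o(j)}$, which proves the lemma.
\end{proof}

Now suppose that Lemma \ref{lem:structure} fails for some $m,\beta,\eps$.
Then for each $i\ge4$ there is a piece $A$, stable for some $c\le1/i$, that satisfies neither (a) nor (b) with $\eta=1/i$.
We suppress $i$ from the notation.
Below, $o(1)$ refers to $i\to\infty$, constants do not depend on $i$, and all claims are for sufficiently large $i$.
Rescale $f$ and $w$ so that $X(A)=W(A)=1$.

Since (a) fails, we have:
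\begin{itemize}
\item[(F1)] Edge sets of bounded $w$-weight have mass $o(1)$, uniformly.
In particular, the edges that cross any one source have mass $o(1)$.
\end{itemize}
Define the \emph{score} of a node set by $\score(U):=q(U)\nu(U)^{1/\beta}$.
Then $\Psi(A[U])\le\nu(U)^{1-c}\score(U)^c$, and stability has two consequences:
\begin{itemize}
\item[(F2)] Every partition of $V$ has total score at least $1$.
\item[(F3)] Let $a,b>0$ be constants.
Suppose that the parts of a partition form two families, of masses $x$ and $1-x$, with total scores at most $a$ and $b$.
Then $a^xb^{1-x}\ge1/3$.
\end{itemize}
The first is H\"older's inequality.
For the second, let $H(x)\le\ln2$ be the binary entropy in nats.
Uniformly in $x$, H\"older's inequality gives
$$1\le x^{1-c}a^c+(1-x)^{1-c}b^c=1+c\big(H(x)+x\ln a+(1-x)\ln b\big)+O(c^2),$$
and (F3) follows because $c\to0$.

\paragraph{Step 1: Most nodes have large pasts and futures.}
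We claim that for each $\rho>0$ there is $\tau>0$ such that, for every set $R$ that no edge leaves,
\begin{equation}\label{eq:cones}
\nu\{v\in R:\nu(v^\downarrow\cap R)\le\tau\}\le\rho\qquad\text{and}\qquad\nu\{v\notin R:\nu(v^\uparrow\setminus R)\le\tau\}\le\rho.
\end{equation}
We prove the first inequality; the second is the same with the order reversed.

Let $N$ be the set in question, and suppose that $\nu(N)>\rho$.
Any node between two nodes of $N$ is in $N$, so $\score(V\setminus N)\le2$.
We will partition $N$ into parts of small total score.

Choose a probability distribution $\lambda$ on $N$ that maximizes $\sum_{v\in N}\nu(v)\ln\lambda(v^\uparrow)$, where terms with $\nu(v)=0$ are omitted.
Moving $\lambda$ towards a point $y\in N$ cannot increase this sum, so
\begin{equation}\label{eq:opt}
\sum_{v\in N,\ v\preceq y}\frac{\nu(v)}{\lambda(v^\uparrow)}\le1.
\end{equation}
The nodes of $N$ with $\lambda(v^\uparrow)=0$ have no mass, and they form one part, of score $0$.

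Draw an infinite sequence of independent samples from $\lambda$.
Label every other $v\in N$ by the pair $(j,y)$, where $2^{-j-1}<\lambda(v^\uparrow)\le2^{-j}$ and $y$ is the first sample in $v^\uparrow$.
Call $j$ the \emph{level} of $v$.
The nodes labeled $(j,y)$ have mass at most $2^{-j}$ by \eqref{eq:opt}.
They also have mass at most $\tau$, since they lie in $y^\downarrow\cap R$ and $y\in N$.

Along a segment, the heads of level $j$ are consecutive.
Two successive ones $v\preceq v'$ receive different labels with probability
$$1-\lambda(v'^\uparrow)/\lambda(v^\uparrow)\le\ln\big(\lambda(v^\uparrow)/\lambda(v'^\uparrow)\big).$$
These probabilities sum to at most $\ln2$, so each level splits into at most two runs in expectation.
Hence, for some outcome, the parts of $N$ have total score at most
$$a:=2\sum_{j\ge0}\min\{\tau,2^{-j}\}^{1/\beta}.$$
As $\tau\to0$ we have $a\to0$.
Once $2a^\rho<1/3$, this contradicts (F3).

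\paragraph{Step 2: The typical sources have bounded total weight.}
Put $\delta:=\eps^{m+1}(1-\beta/(m+1))$.
Choose $\rho_1>0$ with $\sqrt{2\rho_1}<\delta/2$, and take $\tau_1<1$ from Step 1.
Call $s\in S(A)$ \emph{heavy} if its own edges have mass more than $\tau_1/4$.
Call it \emph{central} if $\tau_1/2\le\nu(R_s)\le1-\tau_1/2$.

Suppose that $s$ is not heavy, and that an edge of $A$ on a path $\pi$ with source $s$ has a head $v$ with $\nu(v^\uparrow),\nu(v^\downarrow)>\tau_1$.
Then $\nu(R_s)>\tau_1$, because $v^\uparrow\subseteq R_s$.
By (P3) and (P2), each edge with head in $v^\downarrow\cap R_s$ either lies on $\pi$ or crosses $s$.
So $\nu(v^\downarrow\cap R_s)\le\tau_1/4+o(1)$ by (F1), and $s$ is central.
Applying \eqref{eq:cones} with $R=V$ and $R=\emptyset$, we conclude that the edges whose sources are neither heavy nor central have mass at most $2\rho_1$.

Let $x_s$ be the $w$-weight of the edges of $A$ that cross $s$.
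If $s$ is central, then (F2) for the partition $\{R_s,V\setminus R_s\}$ gives
$$1\le(1+x_s)(1-\tau_1/2)^{1/\beta},\qquad\text{so}\qquad x_s\ge\tau_1/(2\beta).$$
Since $\sum_sf(s)x_s=1$, the central sources have total $f$-weight at most $K:=2\beta/\tau_1$.

\paragraph{Step 3: Classes of sources that rarely cross themselves.}
Choose $\rho_2>0$ with $\sqrt{3\rho_2K}<\delta/2$.
Take $\tau_2$ from Step 1, and choose an integer $t$ with $(1-\tau_2/2)^t\le\rho_2$.
Sample edges $e_j=(u_j,v_j)$, for $1\le j\le t$, independently from $\nu$.
The \emph{signature} of a source $s$ records which of the nodes $u_j,v_j$ lie in $R_s$.
Let $Y_s$ be the set of nodes $v$ such that, for all $j$,
$$v_j\preceq v\ \Longrightarrow\ u_j\notin R_s\qquad\text{and}\qquad v\preceq v_j\ \Longrightarrow\ v_j\in R_s.$$
This set depends on $s$ only through its signature.
If $s$ is not the source of any $e_j$, then (P1)--(P3) show that all paths with source $s$ lie in $Y_s$.

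Fix $s$, and let $v$ be a node outside the two sets in \eqref{eq:cones} for $R=R_s$.
If $v\in R_s$, then by (F1) each sample violates the first implication with probability at least $\tau_2-o(1)$.
If $v\notin R_s$, then each sample violates the second with probability at least $\tau_2$.
Hence $\mathbb E[\nu(Y_s)]\le3\rho_2$.
We can therefore fix the samples so that
\begin{equation}\label{eq:slab}
\sum_{\text{segments }\pi}w(\pi)\,\nu(Y_{s(\pi)})\le3\rho_2.
\end{equation}

Now partition $S(A)$ into \emph{classes}.
Each heavy source, and each source of a sampled edge, forms a singleton class.
The remaining non-central sources form class $0$.
The remaining central sources are grouped by signature into \emph{regular} classes.
Adding empty classes if necessary, the number of classes is a constant $M$.

Also partition $V$ into $4^t$ \emph{cells}, according to which of the relations $v_j\preceq v$ and $v\preceq v_j$ hold.
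Each relation changes at most once along a path, so each segment splits into at most $2t+1$ runs.

Let $X_z(C)$ be the weight of the crossings with head in cell $C$ whose source and edge both belong to class $z$.
For a singleton class this is $0$, and for class $0$ its sum over the cells is at most $2\rho_1$.
For a regular class $z$, it vanishes outside the cells that make up the common set $Y_z$ of the class.
Its sum is then at most $f_zW_z$, where $f_z$ is the $f$-weight of the class and $W_z$ is the weight of its segments.
By Cauchy--Schwarz, Step 2 and \eqref{eq:slab},
\begin{equation}\label{eq:diag}
\sum_{z,C}\sqrt{\nu(C)X_z(C)}\le\sqrt{2\rho_1}+\sum_{z\text{ regular}}\sqrt{f_z\cdot W_z\,\nu(Y_z)}\le\sqrt{2\rho_1}+\sqrt{3\rho_2K}<\delta.
\end{equation}

\paragraph{Step 4: Passing to a limit.}
Define $F:V\to\rr^M$ by letting $F_z(v)$ be the total $f$-weight of the sources $s$ in class $z$ with $v\in R_s$.
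For $e=(u,v)$, put $\Delta(e):=F(v)-F(u)$.
This vector is nonnegative, and $\nu(e)=w(e)\|\Delta(e)\|_1$.

Let $\Omega$ be a disjoint union of tori $\rr^M/\zz^M$, one for each cell.
Map each node $v$ to the point $\iota(v):=F(v)\bmod\zz^M$ of the torus of its cell.
Define a measure $T_{zz'}$ on $\Omega$ by placing mass $w(e)\Delta_z(e)$ at $\iota(v)$ for each edge $e=(u,v)\in A$ of class $z'$.
Thus $T_{zz'}$ records the crossings of sources of class $z$ by edges of class $z'$, and $\sum_{z,z'}T_{zz'}$ is the image of $\nu$.

Since $\Omega$ is compact, we may pass to a subsequence on which all these measures converge weakly.
Write the limits as $\phi_{zz'}\mu$, where $\mu$ is a probability measure and $\phi(x)$ is a nonnegative matrix with entry sum $1$.
By \eqref{eq:diag} and Cauchy--Schwarz on each torus,
\begin{equation}\label{eq:limitdiag}
\int\sum_z\sqrt{\phi_{zz}}\,d\mu<\delta.
\end{equation}

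We check the hypothesis of Lemma \ref{lem:dimension} on the torus of a cell $C$.
Let $\psi$ be a smooth periodic function on $\rr^M$.
For $e=(u,v)$, Taylor's theorem gives
$$\langle\nabla\psi(F(v)),\Delta(e)\rangle=\psi(F(v))-\psi(F(u))+O_\psi\big(\min\{\|\Delta(e)\|_1,\|\Delta(e)\|_1^2\}\big).$$
Multiply by $w(e)$ and sum over the edges of $A[C]$ of class $z'$.
The left side becomes $\sum_z\int\partial_z\psi\,dT_{zz'}$.
The differences telescope along each run, so they contribute at most $(4t+2)\|\psi\|_\infty$ in absolute value.

For the error term, fix any $\kappa>0$.
The edges with $\|\Delta(e)\|_1\le\kappa$ contribute $O_\psi(\kappa)$.
The other edges have $w$-weight at most $1/\kappa$, so they contribute $o(1)$ by (F1).
The error therefore vanishes in the limit, and Lemma \ref{lem:dimension} applies.

\paragraph{Step 5: Finding a point of low rank.}
Translate the dyadic grids on each torus by a common vector, chosen so that all cube boundaries have $\mu$-measure zero.
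Consider the cubes $Q$ of side $1/J$, where $J$ is a fixed large power of two.
Their preimages $U_Q:=\iota^{-1}(Q)$ partition $V$, and $\nu(U_Q)\to\mu(Q)$.

Each coordinate of $F$ is monotone along a segment $\pi$.
So $\pi$ splits into at most $2t+1+M+J\sum_{e\in\pi}\|\Delta(e)\|_1$ runs, and therefore
\begin{equation}\label{eq:grid}
\sum_Qq(U_Q)\le2t+1+M+J\le2J.
\end{equation}

We claim that
\begin{equation}\label{eq:rank}
\mu\{x:\rank\phi(x)>m\}\le\beta/(m+1).
\end{equation}
Otherwise, choose $\xi$ smaller than this measure and $\beta'<m+1$ such that $\xi\beta'>\beta$.
By Lemma \ref{lem:dimension} and Fatou's lemma, for all large $J$ the cubes with $\mu(Q)<J^{-\beta'}$ have total measure more than $\xi$.
By \eqref{eq:grid}, their preimages have total score at most $2J^{1-\beta'/\beta}$, and the other preimages have total score at most $2J$.
Then (F3) gives $2J^{1-\xi\beta'/\beta}\ge1/3$, which is false for large $J$.
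This proves \eqref{eq:rank}.

By \eqref{eq:limitdiag} and Markov's inequality, the points with $\sum_z\sqrt{\phi_{zz}}>\eps^{m+1}$ have measure less than $1-\beta/(m+1)$.
Together with \eqref{eq:rank}, this shows that $\phi(x)$ satisfies the hypotheses of Lemma \ref{lem:coloring} on a set of positive measure.
By the martingale convergence theorem, this set contains a point $x$ such that the dyadic cubes containing $x$ have positive measure, and the averages of $\phi$ over them tend to $\phi(x)$.

Color the classes by applying Lemma \ref{lem:coloring} to $\phi(x)$.
For a sufficiently small cube $Q\ni x$, the flagged entries satisfy
$$\sum_{(z,z')\text{ flagged}}\int_Q\phi_{zz'}\,d\mu<C_m\eps^m\mu(Q).$$
By weak convergence, the flagged crossings with head in $U_Q$ have weight at most $C_m\eps^m\nu(U_Q)$ for large $i$.
Moreover, $\nu(U_Q)\to\mu(Q)>0$, and $q(U_Q)$ is bounded by \eqref{eq:grid}.
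So (b) holds with $\eta=1/i$ for large $i$ in our subsequence.
This contradiction proves Lemma \ref{lem:structure}.

\section{Applications to Directed Steiner Network}

We use the algorithm of \cite{AB24}, with a different threshold.
Let $OPT$ be the size of the smallest preserver.
A demand pair $(s,t)$ is \emph{$h$-thin} if fewer than $h$ nodes lie on $s\leadsto t$ paths, and it is \emph{$h$-thick} otherwise.
We need two results from \cite{BBMRY13,CDKL17}, in the form stated in \cite[Section 3]{AB24}.

\begin{lemma}\label{lem:prior}
For fixed $\alpha\ge0$ and $\eps>0$, UDSN instances with $OPT\le n^{4/5-\alpha}$ can be approximated within a factor $O(n^{3/5-\alpha/3+\eps})$ in polynomial time.
Also, for any $h\ge1$, one can find in polynomial time a subgraph on $\Oish(h\cdot OPT)$ edges that connects all $h$-thin pairs with high probability.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:udsn}]
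Let $c\le1/10$ be a constant for which Theorem \ref{thm:range} holds with $\delta=1/8$.
Put $\gamma:=c/10$.
We run two algorithms and keep the better solution.
If $OPT\le n^{5/7-4\gamma}$, then the first part of Lemma \ref{lem:prior}, with $\eps=\gamma/3$, gives ratio $O(n^{4/7-\gamma})$.
So suppose that $OPT>n^{5/7-4\gamma}$.

Set $h:=n^{4/7-\gamma}$, and connect the thin pairs by the second part of Lemma \ref{lem:prior}.
Sample a set $S$ of $\sigma=\widetilde\Theta(n^{3/7+\gamma})$ nodes, so that with high probability $S$ meets a path of every thick pair.
Let $T$ be the set of endpoints of thick pairs; we may assume $|T|\le2\,OPT$.
Connect the thick pairs by minimal preservers for $S\times T$ and $T\times S$.
By reversing edges if needed, each has at most $\rpp(n,p,\sigma)$ edges, where $p:=2\sigma\cdot OPT$.

We have $n/OPT\le n^{2/7+4\gamma}$ and
$$n\Lambda^{1/2}/OPT=\Oish\left(n^{13/14+\gamma}/\sqrt{OPT}\right).$$
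If $OPT\ge n^{6/7}$, then the bound of \cite{AB24} gives ratio $\Oish(n^{1/2+\gamma})$ for the thick pairs.
Otherwise $p\le n^{7/8}\sigma$ and $\Lambda\ge n^{1/2}$ for large $n$.
Then Theorem \ref{thm:range} gives ratio $\Oish(n^{4/7+3\gamma-c/2})=\Oish(n^{4/7-2\gamma})$ for the thick pairs.
The overall ratio is $\Oish(n^{4/7-\gamma})$.
\end{proof}

\section{Reachability Preserver Lower Bounds}

As in \cite{Beh46,CE06,AB24}, we obtain unique paths from a convex set of directions.
To save on sources, we let parallel paths share a source whenever they lie in the same supporting hyperplane.

\subsection{Proof of Theorem \ref{thm:lower}}

\paragraph{The Construction.}
Let $r,\ell$ be positive integers.
The nodes are the triples
$$(t,x,y)\in\{0,\dots,\ell\}\times[2\ell r]^{k-1}\times[2k\ell r^2].$$
A \emph{start node} is a node $(0,x,y)$ with $x\in[\ell r]^{k-1}$ and $y\in[k\ell r^2]$.
For each start node and each $a\in[r]^{k-1}$, add the path that takes $\ell$ steps $(1,a,|a|^2)$ from that node.
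This gives $k\ell^kr^{2k}$ paths.
They are edge-disjoint, since an edge determines both $a$ and the start node.

Define
$$h_a(t,x,y):=y-2\langle a,x\rangle+|a|^2t.$$
For each $a$, and each of the $O(\ell r^2)$ values $z$ that $h_a$ takes on start nodes, add a source $s_{a,z}$ with an edge to every start node on which $h_a=z$.
For each path with direction $a$ on which $h_a=z$, add a demand pair from $s_{a,z}$ to the last node of the path.

A step in direction $a'$ increases $h_a$ by $|a-a'|^2$.
Any walk that serves this demand pair has $h_a=z$ at its start node and at its last node.
So all of its steps have direction $a$, and it follows the intended path.
Hence a preserver must keep all edges of all the paths.

\paragraph{Setting the Parameters.}
Take $b$ copies of the construction that share their sources and are otherwise disjoint.
The resulting instance has $O(b\ell^{k+1}r^{k+1})$ nodes, $O(b\ell^kr^{2k})$ demand pairs and $O(\ell r^{k+1})$ sources.
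It needs at least $b\ell^{k+1}r^{2k}$ edges.

Given $n,p,\sigma$, define real numbers
$$r:=\Lambda^{1/(2k)},\qquad\ell:=\sigma/r^{k+1},\qquad b:=n/(\ell r)^{k+1}.$$
Then $b\ell^kr^{2k}=p$, and the desired bound is $b\ell^{k+1}r^{2k}=nr^{k-1}=p\ell$.
Since $\ell r=\sqrt{n\sigma/p}$, the hypothesis on $p$ gives $b\ge1$.

Let $C$ be a large constant depending on $k$.
If $r<1$, the desired bound is $O(n)$, and a single path attains it.
If $\ell<C$, the desired bound is $O(p)$, and a directed biclique attains it.
Otherwise, use the construction with parameters $\lfloor r\rfloor$, $\lfloor\ell/C\rfloor$ and $\lfloor b\rfloor$.
It has at most $n$ nodes, $p$ pairs and $\sigma$ sources, and it needs $\Omega(nr^{k-1})$ edges.

\subsection{Proof of Corollary \ref{cor:tight}}

The hypotheses give $\sigma^{k+2}\ge p\sigma\ge n$.
Let $c_0\le1$ be a constant for which Theorem \ref{thm:main} holds, and put $c:=c_0/(k+2)$.
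Then $p\sigma^{1-c_0}\le n$, which gives the upper bound.

For the lower bound, the case $k=1$ is the trivial $\Omega(n)$.
For $k\ge2$, we have $\sigma\le p\le n$ and
$$(p/\sigma)^{k+1}=(p\sigma)^{k-1}(p/\sigma^k)^2\ge n^{k-1},$$
so Theorem \ref{thm:lower} applies.

\begin{thebibliography}{99}

\bibitem{AB24} A.~Abboud and G.~Bodwin. Reachability preservers: New extremal bounds and approximation algorithms. \emph{SIAM J. Comput.}, 53(2):221--246, 2024. arXiv:1710.11250.

\bibitem{All72} W.~K.~Allard. On the first variation of a varifold. \emph{Ann. of Math.}, 95, 1972.

\bibitem{Arr18} A.~Arroyo-Rabasa. An elementary approach to the dimension of measures satisfying a first-order linear PDE constraint. arXiv:1812.07629, 2018.

\bibitem{ADHR19} A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch, and F.~Rindler. Dimensional estimates and rectifiability for measures satisfying linear PDE constraints. \emph{Geom. Funct. Anal.}, 29, 2019.

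\bibitem{Beh46} F.~A.~Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.

\bibitem{BBMRY13} P.~Berman, A.~Bhattacharyya, K.~Makarychev, S.~Raskhodnikova, and G.~Yaroslavtsev. Approximation algorithms for spanner problems and directed Steiner forest. \emph{Inform. and Comput.}, 222, 2013.

\bibitem{BHT23} G.~Bodwin, G.~Hoppenworth, and O.~Trabelsi. Bridge girth: A unifying notion in network design. In \emph{FOCS}, 2023. arXiv:2212.11944.

\bibitem{BL25} G.~Bodwin and T.~Le. Improved online reachability preservers. In \emph{SODA}, 2025. arXiv:2410.20471.

\bibitem{BI75} E.~M.~Bronshtein and L.~D.~Ivanov. The approximation of convex sets by polyhedra. \emph{Siberian Math. J.}, 16, 1975.

\bibitem{CCTY26} Yanyu Chen, Yu Chen, Z.~Tan, and M.~Yang. Improved bounds on distance preservers. arXiv:2611.05878, 2026.

\bibitem{CDKL17} E.~Chlamt\'a\v{c}, M.~Dinitz, G.~Kortsarz, and B.~Laekhanukit. Approximating spanners and directed Steiner forest: Upper and lower bounds. In \emph{SODA}, 2017.

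\bibitem{Coh97} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. System Sci.}, 55, 1997.

\bibitem{CE06} D.~Coppersmith and M.~Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM J. Discrete Math.}, 20, 2006.

\bibitem{Dud74} R.~M.~Dudley. Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory}, 10, 1974.

\bibitem{GL21} W.~T.~Gowers and J.~Long. The length of an $s$-increasing sequence of $r$-tuples. \emph{Combin. Probab. Comput.}, 30, 2021. arXiv:1609.08688.

\bibitem{Joh48} F.~John. Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R.~Courant}, 1948.

\bibitem{Loh15} P.-S.~Loh. Directed paths: from Ramsey to Ruzsa and Szemer\'edi. arXiv:1505.07312, 2015.

\bibitem{Mat95} P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

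\end{thebibliography}

\end{document}
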